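\documentclass[11pt,leqno]{article}
\usepackage[sc]{mathpazo}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[top=3cm,bottom=3cm,left=3.4cm,right=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=black,linkcolor=black}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\lau}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cd}{cd}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
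\newtheorem*{cor*}{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\title{The conjectures of Artin and Kato--Kuzumaki\\ for totally $p$-adic numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that every algebraic extension of the field of totally $p$-adic numbers satisfies Kato--Kuzumaki's conjecture away from $p$. When $p$ is large in terms of $d$, we also prove that forms of degree $d$ in more than $d^2$ variables have non-trivial zeros over these fields. Both results come from a statement over number fields: for a hypersurface in this range, however singular, the local solutions at all the relevant places can be found on one smooth geometrically integral variety.
\end{abstract}

\tableofcontents

\section*{Introduction}

A field is $C_i(d)$ if every hypersurface of degree $d$ in $\PP^n$ with $d^i\leq n$ has a rational point, and $C_i$ if this holds for all $d$. Artin expected $p$-adic fields and totally imaginary number fields, which have cohomological dimension $2$, to be $C_2$. Terjanian \cite{Ter} disproved this, but Ax and Kochen \cite{AK} showed that $\Q_p$ is $C_2(d)$ once $p$ is large in terms of $d$.

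Kato and Kuzumaki \cite{KK} proposed a correction. For a variety $X$ over a field $K$, let $\mathrm{N}_q(X/K)$ be the subgroup of the Milnor group $\mathrm{K}_q(K)$ generated by norms from the closed points of $X$. Call $K$ a $C_i^q$ field if $\mathrm{N}_q(X/L)=\mathrm{K}_q(L)$ whenever $L/K$ is finite and $X\subseteq\PP^n_L$ is a hypersurface of degree $d$ with $d^i\leq n$. Thus $C_i^0$ asks for zero-cycles of degree $1$ in place of points. In characteristic zero, their conjecture says that $K$ is $C_i^q$ exactly when $\cd(K)\leq i+q$. It fails for some specially constructed fields \cite{CTM}, and the problem is to decide it for the fields of arithmetic.

Wittenberg \cite{Wit} proved $C_1^1$ for $p$-adic fields and totally imaginary number fields. Izquierdo \cite{Izq} proved the conjecture for complex function fields. Gambardella and Kartas \cite{GK} extended this to iterated Laurent series over such fields and obtained analogues for perfect fields of positive characteristic. Their transfer principles pass from a residue field to a henselian field. None of these results gives $C_2^0$ for a totally imaginary number field.

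For smooth hypersurfaces one expects $C_2^0$ to reduce to a local question, through the Hasse principle. For singular ones there is an earlier difficulty: the local solutions at different places may lie on different strata. For instance,
\[
(x^2-13)(x^2-17)(x^2-221)
\]
has a root in every $\Q_p$, but none in a number field in which $3$ and $5$ split completely. We show that in the range $d^2\leq n$ this difficulty disappears away from finitely many primes.

There is a classical family of fields for which this suffices. Given a number field $k$ and a non-empty finite set $S$ of finite places, let $k^S\subseteq\overline{\Q}$ be the largest extension of $k$ in which the places of $S$ split completely. For $k=\Q$ and $S=\{p\}$ it is the field of totally $p$-adic numbers. The field $k^S$ has cohomological dimension $2$ and is not henselian. By Moret-Bailly \cite{MB} and Pop \cite{Pop}, smooth geometrically integral varieties over it satisfy a local-global principle.

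\subsection*{Main results}

We say that $K$ is $C_i^q$ \emph{at} a prime $\ell$ if the torsion groups $\mathrm{K}_q(L)/\mathrm{N}_q(X/L)$ above have no $\ell$-torsion.

\begin{thmalpha}\label{thmA}
Let $K$ be an algebraic extension of $k^S$, and let $\ell$ be a prime lying under no place of $S$. For all $i,q\geq 0$, the field $K$ is $C_i^q$ at $\ell$ if and only if $\cd_\ell(K)\leq i+q$.
\end{thmalpha}

\noindent In particular, over the totally $p$-adic numbers, a hypersurface in $\PP^n$ of degree $d$ prime to $p$ has a zero-cycle of degree $1$ as soon as $d^2\leq n$. The main case of Theorem~\ref{thmA} is $(i,q)=(2,0)$. It follows from a statement about number fields, in which $d_\ell$ denotes the largest power of $\ell$ dividing $d$.

\begin{thmalpha}\label{thmB}
Let $k$ be a number field and $\ell$ a prime. Let $X\subseteq\PP^n_k$ be defined by forms of degrees $d_1,\dots,d_r$ with $\sum_j (d_j)_\ell^2\leq n$. Then there are a finite extension $k'/k$ of degree prime to $\ell$, a smooth projective geometrically integral $k'$-variety $Z$ and a $k$-morphism $Z\to X$ with the following property. For every finite place $w\nmid\ell$ of $k'$, the variety $Z_{k'_w}$ has a closed point of degree prime to $\ell$.
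\end{thmalpha}

\noindent For rational points we obtain a simultaneous form of the Ax--Kochen theorem.

\begin{thmalpha}\label{thmC}
For every $d$ there is an integer $p_0(d)$ with the following property. Let $k$ be a number field and $X\subseteq\PP^n_k$ a hypersurface of degree $d$ with $d^2\leq n$. Then $X$ contains a smooth geometrically integral locally closed subvariety which has a $k_v$-point for every finite place $v$ of residue characteristic at least $p_0(d)$.
\end{thmalpha}

\begin{cor*}
If the places of $S$ have residue characteristic at least $p_0(d)$, then every algebraic extension of $k^S$ is $C_2(d)$.
\end{cor*}

\noindent Concretely, a rational form of degree $d$ in more than $d^2$ variables has a non-trivial zero over a number field in which any prescribed finite set of primes $\geq p_0(d)$ splits completely. Reduced norms show that $d^2$ is optimal, and Terjanian's quartic shows that some primes must be excluded.

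These results fall short of the main goal. We do not prove that totally imaginary number fields are $C_2^0$, nor do we obtain Theorem~\ref{thmA} at the primes under $S$ (see Remark~\ref{rem wild}).

\subsection*{Outline of proofs}

\subsubsection*{Proof sketch of Theorems \ref{thmA} and \ref{thmB}}
We select $Z$ by an invariant which does not depend on the place. In the range $d\leq n$, the Euler characteristic serves this purpose, as in \cite{ELW} and \cite{Wit}. In the range $d^2\leq n$, we use the cobordism class modulo Landweber's ideal $I_2=(\ell,v_1)$. Modulo $I_2$, multiplication by $d$ in the universal formal group vanishes to order exactly $d_\ell^2$. This forces some smooth projective variety mapping to $X$ to have class outside $I_2$. On the other hand, a computation on a regular model shows that, for $p\neq\ell$, a $p$-adic variety without closed points of degree prime to $\ell$ has class in $I_2$.

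This last statement has two precedents. Esnault, Levine and Wittenberg \cite{ELW} proved its analogue for algebraically closed residue fields, where the ideal is $(\ell)$, and our use of alterations follows theirs. In topology, the same ideals govern actions of abelian $\ell$-groups without fixed points \cite{CF,tD}.

\subsubsection*{Proof sketch of Theorem \ref{thmC}}
Suppose that each stratum of $X$ fails to have a point at some large place. After taking an ultraproduct, the Ax--Kochen/Ershov principle turns each failure into an open condition on formal arcs in a parameter space. We draw one irreducible curve through all these arcs, over a pseudo algebraically closed field. Such a field is $C_1$ by Koll\'ar \cite{Kol}, so the function field of the curve is $C_2$. A point of $X$ over this function field lies on a single stratum, which is a contradiction. For a geometric approach to the classical theorem, at one place, see Denef \cite{Den}.

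\subsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec prelim} gathers facts on totally $S$-adic numbers, cobordism and valued fields.
\item Section~\ref{sec cob} treats cobordism classes of $p$-adic varieties and proves Theorem~\ref{thmB}.
\item Section~\ref{sec KK} proves Theorem~\ref{thmA}.
\item Section~\ref{sec AK} proves Theorem~\ref{thmC} and its corollary.
\end{itemize}

\section{Preliminaries}\label{sec prelim}

Throughout, $\ell$ is a prime. A variety is \emph{$\ell$-isotropic} if it has a closed point of degree prime to $\ell$, or equivalently a zero-cycle of degree prime to $\ell$. This property is preserved by field extensions.

\subsection{Totally \texorpdfstring{$S$}{S}-adic numbers}

\begin{fact}[{\cite[Th\'eor\`eme~1.3]{MB}, \cite{Pop}}]\label{fact MB}
A smooth geometrically integral $k$-variety which has a $k_v$-point for every $v\in S$ has a $k^S$-point.
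\end{fact}

\begin{lemma}\label{lem LG}
Let $k_1/k$ be a finite extension and $V$ a smooth quasi-projective geometrically integral $k_1$-variety. Let $w$ range over the places of $k_1$ above $S$.
\begin{enumerate}
\item If $V(k_{1,w})\neq\emptyset$ for all $w$, then $V(k_1k^S)\neq\emptyset$.
\item If $V$ is $\ell$-isotropic over every $k_{1,w}$, then it is $\ell$-isotropic over $k_1k^S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $k_0=k_1\cap k^S$ and let $S_0$ be the set of its places above $S$, so that $k_0^{S_0}=k^S$. The Weil restriction $\mathrm{R}_{k_1/k_0}V$ satisfies the hypotheses of Fact~\ref{fact MB} for $(k_0,S_0)$. Hence $V$ has a point over $k_1\otimes_{k_0}k^S$. This algebra is the field $k_1k^S$, because $k^S/k_0$ is Galois.

(2) Choose extensions $E_w/k_{1,w}$ of degree $m_w$ prime to $\ell$ with $V(E_w)\neq\emptyset$, and put $m=\prod m_w$. By weak approximation and Krasner's lemma, there is a monic $f\in k_1[T]$ of degree $m$ such that $k_{1,w}[T]/(f)\simeq E_w^{m/m_w}$ for all $w$. Some irreducible factor of $f$ has degree prime to $\ell$; let $k_2$ be generated over $k_1$ by one of its roots. Every completion of $k_2$ above $w$ is isomorphic to $E_w$, so $V(k_2k^S)\neq\emptyset$ by (1). Finally, $[k_2k^S:k_1k^S]$ divides $[k_2:k_1]$, because $k_1k^S/k_1$ is Galois.
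\end{proof}

\subsection{Algebraic cobordism}

Put $\Z[\mathbf b]=\Z[b_1,b_2,\dots]$ and $e(\xi)=\xi+b_1\xi^2+b_2\xi^3+\cdots$. The Lazard ring $\LL\subseteq\Z[\mathbf b]$ is generated by the coefficients of the formal group law
\[
\Phi(x,y)=e\bigl(e^{-1}(x)+e^{-1}(y)\bigr).
\]
Multiplication by $m$ is the series $[m](x)=e(m\,e^{-1}(x))\in\LL\pow{x}$. Write
\[
[\ell](x)=\sum_{i\geq1}a_ix^i,\qquad v_1=a_\ell,\qquad I_2=(\ell,v_1)\subseteq\LL .
\]

\begin{fact}[\cite{Lan}]\label{fact Landweber}
The ideals $\ell\LL$ and $I_2$ are prime. The series $[\ell](x)$ has order exactly $\ell$ modulo $\ell\LL$, and exactly $\ell^2$ modulo $I_2$.
\end{fact}

Let $\tau$ be the multiplicative characteristic class, with values in Chow groups tensored with $\Z[\mathbf b]$, which sends a line bundle with first Chern class $\xi$ to $\xi/e(\xi)$. The \emph{class} of a smooth projective variety $Y$ over a field $F$ is
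\[
[Y]=[Y/F]=\deg\tau(T_Y)\in\Z[\mathbf b].
\]
It is invariant under base change. If $Y$ is a variety over a finite separable extension $F'$ of $F$, then $[Y/F]=[F':F]\cdot[Y/F']$. Over any field one has $[Y]\in\LL$, see \cite[Theorem~8.2]{Mer}. We need the following standard consequence.

\begin{lemma}\label{lem integral}
Let $\xi_1,\dots,\xi_s$ be the first Chern classes of line bundles on $Y$, and let $g\in\LL\pow{x_1,\dots,x_s}$. Then
$\deg\bigl(g(e(\xi_1),\dots,e(\xi_s))\,\tau(T_Y)\bigr)\in\LL$.
\end{lemma}

\begin{proof}
We may take $F$ algebraically closed. Write each line bundle as a quotient of two very ample ones. Since $\Phi$ and $[-1](x)$ have coefficients in $\LL$, we reduce to very ample bundles and a monomial $g$. If $j\colon H\hookrightarrow Y$ is a smooth divisor of class $\xi$, then $e(\xi)\tau(T_Y)=j_*\tau(T_H)$. By Bertini's theorem, the degree in question is therefore the class of a smooth complete intersection in $Y$.
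\end{proof}

\begin{fact}[\cite{LM}]\label{fact LM}
Let $F$ have characteristic zero, and let $\Omega_*$ denote algebraic cobordism of quasi-projective $F$-schemes.
\begin{enumerate}
\item The map $Y\mapsto[Y]$ identifies $\Omega_*(\Spec F)$ with $\LL$, and its formal group law with $\Phi$.
\item For $X$ projective, $\Omega_*(X)$ is generated by the classes of morphisms $Y\to X$ with $Y$ smooth, projective and integral.
\item For $X'\subseteq X$ closed, the sequence $\Omega_*(X')\to\Omega_*(X)\to\Omega_*(X\smallsetminus X')$ is exact.
\item (Degree formula.) Let $Y'\to Y$ be a generically finite surjection of degree $\delta$ between smooth projective integral varieties. Then $[Y']-\delta[Y]$ is an $\LL$-linear combination of classes of smooth projective integral varieties which map to $Y$ and have dimension less than $\dim Y$.
\end{enumerate}
\end{fact}

\subsection{Valued fields and PAC fields}

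We use the following case of Gabber's theorem on alterations.

\begin{fact}[{\cite[Theorem~2.4]{IT}}]\label{fact Gabber}
Let $F/\Q_p$ be finite, with $p\neq\ell$, and let $Y$ be an integral projective $F$-variety. There are an integral regular scheme $\Yy$, projective and flat over $\Oo_F$, whose reduced special fibre has strict normal crossings, and a generically finite surjective $F$-morphism $\Yy_F\to Y$ of degree prime to $\ell$.
\end{fact}

A field is \emph{pseudo algebraically closed} (PAC) if every geometrically integral variety over it has a point. Equivalently, it is existentially closed in its regular extensions. Every field has a regular PAC extension, which is countable if the field is \cite[\S13.4]{FJ}.

\begin{fact}[\cite{Kol}]\label{fact Kollar}
A PAC field $\kappa$ of characteristic zero is $C_1$. Hence, by the Lang--Nagata theorem, every finite extension of $\kappa(T)$ is $C_2$.
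\end{fact}

\begin{defi}
A \emph{pseudo-local field} is a henselian valued field whose value group is elementarily equivalent to $\Z$ and whose residue field is PAC of characteristic zero.
\end{defi}

\noindent An ultraproduct of $p$-adic fields with $p\to\infty$ is pseudo-local, by the Lang--Weil estimates.

\begin{lemma}\label{lem AKE}
Let $F$ be pseudo-local and let $\kappa$ be elementarily equivalent to its residue field. Let $D$ be a formula in $s$ variables in the language of rings, without parameters. If $D(F)$ contains a point whose coordinates are algebraically independent over $\Q$, then $D(\kappa\lau t)$ has non-empty interior in $\kappa\lau t^s$.
\end{lemma}

\begin{proof}
After an elementary extension, $F$ has an angular component map. By Pas's theorem \cite{Pas}, the truth of $D(u)$ depends only on the valuations and angular components of $f(u)$, for finitely many non-zero $f\in\Z[u_1,\dots,u_s]$. These are constant near the given point, so $D(F)$ has non-empty interior. This is a first-order property of valued fields, and $F\equiv\kappa\lau t$ by Ax--Kochen/Ershov.
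\end{proof}

\section{Cobordism classes and closed points}\label{sec cob}

\subsection{Varieties over \texorpdfstring{$p$}{p}-adic fields}

Let $F$ be a finite extension of $\Q_p$, with uniformiser $\pi$ and residue field $\F$.

\begin{proposition}\label{prop snc}
Let $\Yy$ be an integral regular scheme, projective and flat over $\Oo_F$, whose reduced special fibre has strict normal crossings. If $Y=\Yy_F$ is not $\ell$-isotropic, then $[Y]\in I_2$.
\end{proposition}

\begin{proof}
Write $\operatorname{div}(\pi)=\sum_{i=1}^s m_iY_i$, with the $Y_i$ smooth and integral over $\F$. Let $E$ be the set of indices $i$ such that $\ell\nmid m_i$.

\medskip\noindent\textbf{Step 1:} For $i\in E$, the field of constants of $Y_i$ has degree divisible by $\ell$ over $\F$.

\smallskip\noindent Otherwise, the Lang--Weil estimates give a closed point $P\in Y_i$ of degree $f$ prime to $\ell$ lying on no other component. Choose regular parameters $t_0,\dots,t_n$ at $P$ such that $\pi$ is a unit times $t_0^{m_i}$. The discrete valuation ring $\Oo_{\Yy,P}/(t_1,\dots,t_n)$ is finite over the henselian ring $\Oo_F$, of rank $m_if$. It defines a closed point of $Y$ of degree prime to $\ell$, a contradiction.

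\medskip\noindent\textbf{Step 2:} Characteristic numbers of the special fibre.

\smallskip\noindent Embed $\Yy$ in some $\PP^N_{\Oo_F}$, with normal bundle $\mathcal N$, and put $T=T_{\PP^N/\Oo_F}|_{\Yy}-\mathcal N$ in $K_0(\Yy)$. Compute the normal bundle of $Y_i$ in $\PP^N_{\Oo_F}$ first through $\Yy$ and then through $\PP^N_\F$. This gives
\begin{equation}\label{eq tangent}
T_{Y_i}=T|_{Y_i}-\Oo(Y_i)|_{Y_i}+1\quad\text{in }K_0(Y_i).
\end{equation}
Let $\mathfrak a$ be the ideal $(\xi_1,\dots,\xi_s)$ of $\Z[\mathbf b]\pow{\xi_1,\dots,\xi_s}$. Define a $\Z[\mathbf b]$-linear map $\varphi\colon\mathfrak a\to\Z[\mathbf b]$ by
\[
\varphi(\xi_i\,g)=\deg_{\F}\Bigl(g\bigl(c_1(\Oo(Y_1)),\dots,c_1(\Oo(Y_s))\bigr)\,\tau(T)\cap[Y_i]\Bigr).
\]
It is well defined: on a monomial divisible by $\xi_i\xi_j$ with $i\neq j$, both prescriptions give the same degree on $Y_i\cap Y_j$. It vanishes on $\mathfrak a^{\dim Y+2}$.

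Put $\zeta=\sum m_i\xi_i$. Specialisation commutes with Chern classes and degrees \cite[\S20.3]{Ful}, and $\Oo(\sum m_iY_i)$ is trivial. Therefore
\begin{equation}\label{eq zeta}
\varphi(\zeta)=[Y],\qquad \varphi(\zeta\,\mathfrak a)=0 .
\end{equation}
Now put $x_i=e(\xi_i)$ and $R=\LL\pow{x_1,\dots,x_s}$. By \eqref{eq tangent}, for $g\in R$ we have $\varphi(x_ig)=\deg_\F(g\,\tau(T_{Y_i}))$. Apply Lemma~\ref{lem integral} to $Y_i$ over its field of constants. Together with Step~1, this yields
\begin{equation}\label{eq int}
\varphi(x_iR)\subseteq\LL\ \text{ for all }i,\qquad \varphi(x_iR)\subseteq\ell\LL\ \text{ for }i\in E .
\end{equation}

\medskip\noindent\textbf{Step 3:} Conclusion.

\smallskip\noindent Set
\[
x=e\Bigl(\sum_{i\notin E}\frac{m_i}{\ell}\,\xi_i\Bigr),\qquad y=e\Bigl(\sum_{i\in E}m_i\xi_i\Bigr).
\]
These are sums of the $x_i$ for the law $\Phi$, so $x\in\sum_ix_iR$ and $y\in\sum_{i\in E}x_iR$. Moreover
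\[
e(\zeta)=\Phi\bigl([\ell](x),y\bigr)\equiv[\ell](x)\pmod{yR}.
\]
For $j\geq1$ put $u_j=\varphi(x^j)$. These elements lie in $\LL$ and vanish for large $j$. Multiply the last congruence by $x^j$, for $j\geq0$, and apply $\varphi$. By \eqref{eq zeta}, \eqref{eq int} and Fact~\ref{fact Landweber}, we obtain
\begin{equation}\label{eq main}
v_1u_{\ell+j}+\sum_{i>\ell}a_iu_{i+j}\equiv
\begin{cases}[Y]&\text{if }j=0,\\ 0&\text{if }j\geq1\end{cases}
\pmod{\ell\LL}.
\end{equation}
The element $v_1$ is non-zero in the domain $\LL/\ell\LL$. By descending induction, the congruences with $j\geq1$ show that $u_i\in\ell\LL$ for all $i>\ell$. The congruence with $j=0$ then reads $[Y]\equiv v_1u_\ell\pmod{\ell\LL}$.
\end{proof}

\begin{thm}\label{thm local}
Suppose that $\ell\neq p$. A smooth projective integral $F$-variety $Y$ with $[Y]\notin I_2$ is $\ell$-isotropic.
\end{thm}

\begin{proof}
Assume that $Y$ is not $\ell$-isotropic, so that no variety mapping to $Y$ is. We show that $[Y]\in I_2$ by induction on $\dim Y$. Let $Y'\to Y$ be given by Fact~\ref{fact Gabber}, of degree $\delta$ prime to $\ell$. Proposition~\ref{prop snc} gives $[Y']\in I_2$. The degree formula and the induction hypothesis give $[Y']-\delta[Y]\in I_2$. As $\delta$ is invertible modulo $I_2$, we are done.
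\end{proof}

\begin{rem}\label{rem wild}
Proposition~\ref{prop snc} allows $\ell=p$. The restriction in Theorem~\ref{thm local}, and hence in Theorem~\ref{thmB}, comes only from Fact~\ref{fact Gabber}. It would be removed by embedded resolution of singularities in mixed characteristic.
\end{rem}

\subsection{Systems of forms}

\begin{proposition}\label{prop class}
Let $k$ be a field of characteristic zero, and let $X\subseteq\PP^n_k$ be defined by forms $f_1,\dots,f_r$ of degrees $d_1,\dots,d_r$ with $\sum_j(d_j)_\ell^2\leq n$. Then some smooth projective integral $k$-variety $Z$ with $[Z]\notin I_2$ maps to $X$.
\end{proposition}

\begin{proof}
We allow the $f_j$ to be zero. Restricting to a linear subspace, we may then assume $n=\sum_j(d_j)_\ell^2$. Let $X_j$ be the zero locus of $f_1,\dots,f_j$, with $X_0=\PP^n$. The bundle $\Oo(d_j)$ is trivial on $X_{j-1}\smallsetminus X_j$. By Fact~\ref{fact LM}(3), its first Chern class operator sends $\Omega_*(X_{j-1})$ into the image of $\Omega_*(X_j)$. Consequently
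\[
\alpha=c_1(\Oo(d_1))\cdots c_1(\Oo(d_r))\cap[\PP^n]\in\Omega_*(\PP^n)
\]
comes from $\Omega_*(X)$.

Write $\prod_j[d_j](x)=\sum_i\gamma_ix^i$. The pushforward of $\alpha$ to $\Spec k$ is $\sum_{i\leq n}\gamma_i[\PP^{n-i}]$. For $d=\ell^am$ with $\ell\nmid m$, the series $[d]$ is the composite of $[m](x)=mx+\cdots$ with $a$ copies of $[\ell]$. By Fact~\ref{fact Landweber}, it has order exactly $\ell^{2a}=d_\ell^2$ over the domain $\LL/I_2$. Hence $\gamma_i\in I_2$ for $i<n$, and $\gamma_n\notin I_2$. The image of $\Omega_*(X)\to\LL$ is therefore not contained in $I_2$, and we conclude by Fact~\ref{fact LM}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Take $Z$ as in Proposition~\ref{prop class} and let $k'$ be its field of constants. Then $Z$ is geometrically integral over $k'$, and $[Z/k]=[k':k]\cdot[Z/k']$. It follows that $\ell\nmid[k':k]$ and $[Z/k']\notin I_2$. Since the class is invariant under base change, Theorem~\ref{thm local} applies to $Z_{k'_w}$ for every finite place $w\nmid\ell$.
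\end{proof}

\section{Applications to Kato--Kuzumaki's conjecture}\label{sec KK}

In this section, $L$ is an algebraic extension of $k^S$ and $\ell$ lies under no place of $S$.

\subsection{The \texorpdfstring{$C_2^0$}{C20} property}

\begin{proposition}\label{prop C20}
Let $X\subseteq\PP^n_L$ be defined by forms of degrees $d_1,\dots,d_r$ with $\sum_j(d_j)_\ell^2\leq n$. Then $X$ is $\ell$-isotropic.
\end{proposition}

\begin{proof}
Descend $X$ to a number field $k_1$ with $k\subseteq k_1\subseteq L$, and take $k'/k_1$ and $Z$ as in Theorem~\ref{thmB}. By Lemma~\ref{lem LG}(2), the variety $Z$ is $\ell$-isotropic over $k'k^S$, and hence so is $X$. The degree $[k'k^S:k_1k^S]$ divides $[k':k_1]$, so it is prime to $\ell$. Thus $X$ is $\ell$-isotropic over $k_1k^S\subseteq L$.
\end{proof}

\subsection{The \texorpdfstring{$C_1^0$}{C10} property}

Here the local input comes from known results.

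\begin{fact}\label{fact strong}
Let $Z$ be a proper variety over a field $E$ with $\ell\nmid\chi(Z,\Oo_Z)$. Then $Z$ is $\ell$-isotropic in each of the following cases.
\begin{enumerate}
\item $E$ is algebraic over $\Q_p^{\mathrm{nr}}$ and $p\neq\ell$ \cite[Theorem~3.1]{ELW}.
\item $E$ is a tame valued field with divisible value group and residue field algebraic over $\F_p$ (\cite[Section~4]{GK}, together with \cite[Corollaire~3.5]{Wit}).
\end{enumerate}
\end{fact}

\begin{lemma}\label{lem cd1}
Let $E$ be algebraic over $\Q_p$, with $p\neq\ell$ and $\cd_\ell(E)\leq1$. Every proper $E$-variety $Z$ with $\ell\nmid\chi(Z,\Oo_Z)$ is $\ell$-isotropic.
\end{lemma}

\begin{proof}
We may replace $E$ by the fixed field of an $\ell$-Sylow subgroup of its absolute Galois group. Then $E$ is tame, its value group $\Gamma$ is divisible by every prime other than $\ell$, and its residue field has pro-$\ell$ absolute Galois group. If the residue field is algebraically closed, Fact~\ref{fact strong}(1) applies. Otherwise $E$ has an unramified cyclic extension of degree $\ell$. Its norm map is surjective because $\mathrm{Br}(E)[\ell]=0$, so $\Gamma=\ell\Gamma$ and Fact~\ref{fact strong}(2) applies.
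\end{proof}

\begin{proposition}\label{prop C10}
If $\cd_\ell(L)\leq1$, then every hypersurface $X\subseteq\PP^n_L$ of degree $d\leq n$ is $\ell$-isotropic.
\end{proposition}

\begin{proof}
We have $\chi(X,\Oo_X)=1$. The Grothendieck group of coherent sheaves on $X$ is generated by the derived pushforwards of the structure sheaves of resolutions of its integral closed subvarieties. So some smooth projective integral $Z$ mapping to $X$ has $\chi(Z,\Oo_Z)$ prime to $\ell$. Its field of constants has degree prime to $\ell$. Replacing $L$ by that field, we may assume $Z$ geometrically integral.

Descend $Z$ to a number field $k_1$ with $k\subseteq k_1\subseteq L$. For each finite subextension $k_2$ of $L/k_1$, let $\Sigma(k_2)$ be the set of places $w$ of $k_2$ above $S$ such that $Z$ is not $\ell$-isotropic over $k_{2,w}$. These finite sets form an inverse system. If none were empty, their limit would provide a place $w$ of $L$ such that $Z$ is not $\ell$-isotropic over $E=\bigcup_{k_2}k_{2,w}$. The absolute Galois group of $E$ is a decomposition subgroup of that of $L$, so $\cd_\ell(E)\leq1$. This contradicts Lemma~\ref{lem cd1}.

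Hence some $\Sigma(k_2)$ is empty. By Lemma~\ref{lem LG}(2), the variety $Z$ is $\ell$-isotropic over $k_2k^S\subseteq L$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}

Choose an integer $m>0$ with $-m\equiv1$ modulo $8p$ for every prime $p$ under $S$. Then $\sqrt{-m}\in k^S$. So $K$ is a union of totally imaginary number fields, and $\cd(K)\leq2$. The property $C_i^q$ at $\ell$ implies $C_{i+1}^q$ at $\ell$, and it implies $C_i^{q+1}$ at $\ell$ by the projection formula. It therefore suffices to treat the pairs with $i+q\leq2$.

For $i=0$, the equivalence holds prime by prime over every field of characteristic zero. This is a known consequence of the norm residue theorem, needed here only in degrees at most $2$; see \cite{KK} and \cite{Wit}.

For $(i,q)=(1,1)$, take a hypersurface and a non-zero element over a finite extension of $K$. Both are defined over a totally imaginary number field, which is $C_1^1$ by \cite[\S6]{Wit}. Norm groups map to norm groups under base change, so $K$ is $C_1^1$.

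For $(i,q)=(2,0)$, apply Proposition~\ref{prop C20} to the finite extensions of $K$, using $d_\ell\leq d$.

For $(i,q)=(1,0)$, one implication is Proposition~\ref{prop C10}. Conversely, suppose $\cd_\ell(K)>1$. Some finite extension of $K$ then carries a central division algebra of degree $d=\ell^a>1$. This algebra remains division over extensions of degree prime to $\ell$. Its reduced norm thus defines a hypersurface of degree $d$ in $\PP^{d^2-1}$ which is not $\ell$-isotropic. \qed

\section{A simultaneous Ax--Kochen theorem}\label{sec AK}

\subsection{Several pseudo-local fields}

\begin{proposition}\label{prop pseudo}
Let $k$ be a field of characteristic zero, and let $X\subseteq\PP^n_k$ be the zero locus of a form of degree $d$ with $d^2\leq n$. Write $X=Z_1\cup\dots\cup Z_m$ with the $Z_a$ locally closed, and let $F_1,\dots,F_m$ be pseudo-local fields containing $k$. Then $Z_a(F_a)\neq\emptyset$ for some $a$.
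\end{proposition}

\begin{proof}
Suppose that $Z_a(F_a)=\emptyset$ for all $a$. We may assume that $k$ is finitely generated over $\Q$.

\medskip\noindent\textbf{Step 1:} Passing to formal arcs.

\smallskip\noindent Choose a dense open $U\subseteq\A^s_\Q$ and a finite \'etale cover $B\to U$, with $B$ integral and $\Q(B)=k$. After shrinking $U$, the form and the decomposition spread out to $\mathcal X=\bigcup\mathcal Z_a\subseteq\PP^n_B$. For a field $F$ of characteristic zero, put
\[
D_a(F)=\{u\in U(F)\ :\ \mathcal Z_{a,b}(F)=\emptyset\text{ for some }b\in B(F)\text{ above }u\}.
\]
This set is defined by a formula without parameters. The inclusion $k\subseteq F_a$ gives a point of $D_a(F_a)$ with algebraically independent coordinates.

Let $\kappa_a$ be an $\aleph_1$-saturated elementary extension of the residue field of $F_a$. It is PAC. By Lemma~\ref{lem AKE}, there are $M\geq0$ and $c_a\in\kappa_a[t,t^{-1}]^s$ such that
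\begin{equation}\label{eq ball}
c_a+t^M\kappa_a\pow t^s\subseteq D_a(\kappa_a\lau t)\qquad\text{for all }a.
\end{equation}

\medskip\noindent\textbf{Step 2:} A common field of constants.

\smallskip\noindent Let $E_a\subseteq\kappa_a$ be generated by the coefficients of $c_a$. It is finite over a purely transcendental extension $R_a$ of $\Q$. Let $\kappa$ be a countable regular PAC extension of the fraction field of $R_1\otimes_\Q\dots\otimes_\Q R_m$. Since $\kappa/R_a$ is regular, the algebra $\kappa'_a=\kappa\otimes_{R_a}E_a$ is a field. It is finite over $\kappa$ and regular over $E_a$.

The fraction field of $\kappa'_a\otimes_{E_a}\kappa_a$ is then regular over $\kappa_a$, so $\kappa_a$ is existentially closed in it. By saturation, there is an $E_a$-embedding $\kappa'_a\hookrightarrow\kappa_a$.

Choose pairwise distinct closed points $P_a\in\A^1_\kappa$ with residue fields $\kappa'_a$. Completing at $P_a$ gives embeddings
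\[
\iota_a\colon\kappa(T)\hookrightarrow\kappa'_a\lau t\hookrightarrow\kappa_a\lau t .
\]

\medskip\noindent\textbf{Step 3:} One curve through all the arcs.

\smallskip\noindent By weak approximation, there is $u_0\in\kappa(T)^s$ with $\iota_a(u_0)\equiv c_a\pmod{t^M}$ for all $a$. Let $g\in\kappa[T]$ be non-zero and vanish to order at least $M$ at each $P_a$. By \eqref{eq ball}, for every $u'\in\kappa[T]^s$ the point $u=u_0+gu'$ satisfies $\iota_a(u)\in D_a(\kappa_a\lau t)$ for all $a$.

The scheme $B\otimes_\Q\kappa(T)$ is integral, because $\kappa(T)/\Q$ is regular. Hilbert's irreducibility theorem over $\kappa(T)$ holds with polynomial specialisations \cite[\S13.2]{FJ}. We may thus choose $u'$ so that the fibre $B_u$ is the spectrum of a field $\Omega$, finite over $\kappa(T)$.

Let $b\in B(\Omega)$ be the tautological point. By Fact~\ref{fact Kollar}, $\mathcal X_b$ has an $\Omega$-point, which lies on some $\mathcal Z_{a,b}$. Since $\iota_a(u)\in D_a(\kappa_a\lau t)$, there is $b_a\in B(\kappa_a\lau t)$ above $\iota_a(u)$ such that $\mathcal Z_{a,b_a}$ has no $\kappa_a\lau t$-point. But $b_a$ is the image of $b$ under an embedding $\Omega\hookrightarrow\kappa_a\lau t$ extending $\iota_a$. This is a contradiction.
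\end{proof}

\subsection{Number fields}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Restricting the form to a linear subspace, we may assume $n=d^2$. Suppose the theorem fails for $d$. For every integer $\nu$, choose a counterexample $(k_\nu,X_\nu)$ to the statement with $p_0(d)=\nu$. Let $(k,X)$ be a non-principal ultraproduct of these pairs, and partition $X$ into smooth integral locally closed subvarieties $Z_1,\dots,Z_m$. For each $a$ we find a pseudo-local field $F_a\supseteq k$ with $Z_a(F_a)=\emptyset$, contradicting Proposition~\ref{prop pseudo}.

Suppose first that $Z_a$ is geometrically integral. Smoothness, geometric integrality and inclusion in $X$ are constructible conditions on the coefficients of defining equations and inequations. Hence $Z_a$ is the ultraproduct of smooth geometrically integral subvarieties $Z_{a,\nu}\subseteq X_\nu$, defined for almost all $\nu$. By the choice of $X_\nu$, there is a place $v_\nu$ of $k_\nu$, of residue characteristic at least $\nu$, at which $Z_{a,\nu}$ has no local point. Take for $F_a$ the ultraproduct of the completions at the $v_\nu$.

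Suppose now that $Z_a$ is not geometrically integral. Being smooth and integral, it is a variety over a non-trivial finite extension of $k$. Take $F_a=\kappa\lau t$, with $\kappa$ a regular PAC extension of $k$. Then $k$ is algebraically closed in $F_a$, so $Z_a(F_a)=\emptyset$.
\end{proof}

\begin{cor}
If the places of $S$ have residue characteristic at least $p_0(d)$, then every algebraic extension $K$ of $k^S$ is $C_2(d)$.
\end{cor}

\begin{proof}
A hypersurface over $K$ descends to a number field $k_1$ with $k\subseteq k_1\subseteq K$. Apply Lemma~\ref{lem LG}(1) to the subvariety given by Theorem~\ref{thmC}.
\end{proof}

\end{document}
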